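\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cm}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spc}{\text{spin}^c}
\newcommand{\proof}{\noindent{\em Proof.}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Monopoles on open symplectic $4$--manifolds\\
and the irreducibility of minimal ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Taubes' non-vanishing theorem to non-compact symplectic
$4$--manifolds of bounded geometry whose symplectic form vanishes on the
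radical of the intersection form. Applied to infinite covers, this shows that
every closed minimal symplectic $4$--manifold is irreducible, whatever its
fundamental group. It also shows that many open $4$--manifolds, for instance
$S^3\times\R$, carry no symplectic form of bounded geometry.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper is about the negative definite pieces that can occur in a
symplectic $4$--manifold. Suppose $X=Z_0\cup_YZ_1$, where $Y$ is a rational
homology sphere of positive scalar curvature and $b_1(Z_0)=b_2^+(Z_0)=0$.
By Fr\o yshov's generalized blow-up formula \cite{Fr1}, the Seiberg--Witten
invariants of $X$ are determined by those of $Z_1$, so they do not see the
fundamental group of $Z_0$. We will show that a symplectic structure on $X$
nevertheless imposes a strong restriction on that group.

The case $Y=S^3$ is the conjecture, going back to Gompf \cite{G1}, that
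minimal symplectic $4$--manifolds are irreducible.
Kotschick--Morgan--Taubes \cite{KMT} applied Taubes' theorem \cite{T} to
finite covers and found that the fundamental group of a negative definite
connected summand has no non-trivial finite quotient. Kotschick \cite{K}
(for $b_2^+>1$) and Hamilton--Kotschick \cite{HK} (for $b_2^+=1$) proved that
in any connected sum decomposition of a minimal symplectic $4$--manifold one
summand is an integral homology sphere. This settles the conjecture when
$\pi_1(X)$ is residually finite. However, some homology $4$--spheres have an
infinite fundamental group without non-trivial finite quotients, such as
Higman's group, and neither the invariants of $X$ nor those of its finite
covers detect such a summand. To our knowledge the general case has remained
open. We settle it by working on an infinite cover.

\begin{thm}\label{thm:closed}
Let $X$ be a closed, connected symplectic $4$--manifold which is separated by
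a rational homology sphere $Y$ admitting a metric of positive scalar
curvature,
\[X=Z_0\cup_YZ_1.\]
If $b_2^+(Z_0)=0$ then $\pi_1(Z_0)$ is normally generated by the image of
$\pi_1(Y)$.
\end{thm}

\begin{cor}\label{cor:irred}
In any smooth connected sum decomposition of a closed symplectic
$4$--manifold $X$, one summand is simply connected and has $b_2^+=0$. If $X$ is
minimal then one summand is a homotopy sphere, that is, $X$ is irreducible.
\end{cor}

\proof By Taubes' theorem and the vanishing theorem for connected sums, one
summand has $b_2^+=0$. If $X$ is minimal then by \cite{K,HK} one summand is an
integral homology sphere. In either case Theorem~\ref{thm:closed} with $Y=S^3$
shows that the summand in question is simply connected.\done

Theorem~\ref{thm:closed} will be deduced from a result about open manifolds.
A symplectic manifold $(M,\om)$ has {\em bounded geometry} if there is a
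compatible almost complex structure $J$ such that the associated metric is
complete and has positive injectivity radius, and such that $J$, the curvature
tensor, and each of their covariant derivatives are bounded. We orient
$4$--dimensional $M$ by $\om^2$. A class $c\in H_2(M;\R)$ is called {\em null}
if $c\cdot b=0$ for all $b\in H_2(M;\R)$. We call $(M,\om)$ {\em admissible} if
\begin{itemize}
\item $M$ is a connected, non-compact $4$--manifold without boundary,
\item $(M,\om)$ has bounded geometry, and
\item $\la[\om],c\ra=0$ for every null class $c$.
\end{itemize}
The last condition is automatic if the intersection form is non-degenerate.
We allow $M$ to have infinite topological type and any number of ends.

\begin{thm}\label{thm:open}
Let $(M,\om)$ be admissible.
\begin{description}
\item[(i)] If $M$ is separated by a rational homology sphere admitting a metric
of positive scalar curvature, then one of the two pieces is compact and has
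$b_2^+=0$.
\item[(ii)] If $\Sigma\subset M$ is a closed, connected, oriented surface of
genus $\gamma\ge1$ such that $[\Sigma]$ is not null and
$\Sigma\cdot\Sigma\ge0$, then
\[2\gamma-2\ge\Sigma\cdot\Sigma+|\la c_1(M,\om),[\Sigma]\ra|.\]
\end{description}
\end{thm}

By Gromov's $h$--principle \cite{Gr}, every connected, open, oriented
$4$--manifold carries a symplectic form. The next corollary shows that this
fails if one asks for bounded geometry. The forms are understood to induce the
given orientation.

\begin{cor}\label{cor:h}
There is no symplectic form of bounded geometry on $S^3\times\R$, nor on the
complement of a point in a closed, connected, oriented $4$--manifold with
$b_2^+>0$. The total space of the oriented $\R^2$--bundle of Euler number $n$
over a closed oriented surface of genus $\gamma$ carries such a form if and
only if $n\le\max(2\gamma-2,0)$.
\end{cor}

\proof The manifolds in the first sentence have no non-zero null classes, so
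part~(i) of the theorem applies. The same holds for the bundles with $n>0$,
and part~(ii) gives $n\le\max(2\gamma-2,0)$. (If $\gamma=0$, add a trivial
handle to the zero-section.) Conversely, for $n=0$ take a product form. If
$n<0$, or if $0<n\le2\gamma-2$, the disk bundle has a symplectic form with
convex boundary; in the second case it is a Stein domain \cite{G2}. Its conical
completion has bounded geometry.\done

Theorem~\ref{thm:open} rests on Theorem~\ref{thm:exist} below, which says that
Taubes' monopole over an admissible manifold persists under all compactly
supported changes of metric and perturbation. The idea of using that monopole
as a boundary condition at infinity is due to Kronheimer--Mrowka \cite{KM2},
who considered asymptotically flat almost K\"ahler ends. Lisca \cite{L}
combined their theory with positive scalar curvature to study symplectic
fillings. Zhang \cite{Z} extended it to ends of bounded geometry on which $\om$
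has a suitably bounded primitive. These hypotheses prevent energy from escaping
to infinity. Neither holds for the covers needed in Theorem~\ref{thm:closed},
which have bounded topology at a fixed scale repeated infinitely often, and
on which $\om$ is not exact outside any compact set. The main new point is
Proposition~\ref{prop:ends}, where the escape of energy is excluded by the
homological condition alone. We do not know whether that condition can be
dropped from Theorem~\ref{thm:open}.

\section{Preliminaries on open symplectic $4$--manifolds}
\label{sec:prelim}

From now on, and until the proof of Theorem~\ref{thm:closed}, $(M,\om)$ is
admissible.

\begin{lemma}\label{lemma:extend}
Let $N\subset M$ be a compact, codimension~$0$ submanifold, and $\eta$ a closed
$2$--form on $M$ which vanishes on every class in $H_2(N;\R)$ whose image in
$H_2(M;\R)$ is null. Then there is a compactly supported closed $2$--form on
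$M$ which agrees with $\eta$ over $N$. In particular, for every compact
$K\subset M$ there is a compactly supported closed $2$--form $\tau$ with
$\tau=\om$ over $K$.
\end{lemma}

\proof The functionals $c\mapsto c\cdot b$ with $b\in H_2(M;\R)$ form a
subspace of the dual of the finite-dimensional space $H_2(N;\R)$. Its
annihilator consists of the classes which are null in $M$. Hence
$[\eta]|_N$ lies in this subspace. So for some compactly supported closed form
$\eta'$ we have $\eta-\eta'=d\lambda$ near $N$. Add to $\eta'$ the exterior
derivative of a cut-off of $\lambda$.\done

Fix $J$ as in the definition of bounded geometry and let $g_0$ be the
associated metric. Multiplying $\om$ by a large constant, we arrange that the
injectivity radius is at least $2$ and that
\[|\nabla J|+|\nabla^2J|+|\mathrm{Riem}|\le\epsilon,\]
where $\epsilon$ is a small absolute constant, subject only to the requirements
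in the proofs of Lemmas~\ref{lemma:energy} and \ref{lemma:linear}.

Let $\rho$ denote Clifford multiplication, with
$\rho(e^i\wedge e^j)=\rho(e^i)\rho(e^j)$ for an orthonormal coframe and
$i\ne j$. For a $\spc$ connection $A$ let $F_A$ be one half of the curvature of
the induced connection on the determinant line. Then $F_{A+a}=F_A+da$, and on
positive spinors
\begin{equation}\label{eqn:lich}
D_A^2=\nabla_A^*\nabla_A+\frac s4+\rho(F_A^+),
\end{equation}
where $s$ is the scalar curvature. For the canonical $\spc$ structure one has
$S^+=\mathbb C\Phi_0\oplus\Lambda^{0,2}$, where $\Phi_0$ is a unit spinor with
$\rho(\om)\Phi_0=-2i\Phi_0$. Let $A_0$ be the $\spc$ connection with
$\la\nabla_{A_0}\Phi_0,\Phi_0\ra=0$. As Taubes \cite{T} observed, $d\om=0$
implies $D_{A_0}\Phi_0=0$. We write $x_0=(A_0,\Phi_0)$.

We will also need to twist by a Hermitian line bundle $E$. A configuration
$x=(A,\Phi)$ then consists of a unitary connection on $E$, whose curvature
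we denote by $f=F_A-F_{A_0}$, and a section $\Phi=\al\Phi_0+\beta$ of
$S^+\otimes E$. Write
\[\nabla_A=\nabla+B,\]
where $\nabla$ preserves the splitting of $S^+\otimes E$ and $B$ interchanges
the two summands. The tensor $B$ does not depend on the connection on $E$, and
$B$, its first derivative and $F_{A_0}$ are $O(\epsilon)$. Set
\[\si=(\Phi\Phi^*)_0-(\Phi_0\Phi_0^*)_0,\]
where $(\cdot)_0$ denotes the trace-free part. Direct computation gives
\begin{gather}
|\si|^2:=\tr(\si^2)\ge\tfrac12(1-|\al|^2)^2+|\beta|^2,\label{eqn:sigma}\\
\la\rho(f^+)\Phi_0,\Phi_0\ra\,d\mathrm{vol}=-if\wedge\om.\label{eqn:flux}
\end{gather}

Fix an integer $k\ge4$. Because of the bounded geometry, the Sobolev embedding
and multiplication theorems and the elliptic estimates hold over $M$,
compactly supported sections are dense in $L^2_k$, and sections in $L^2_k$ tend
to zero at infinity.

\begin{lemma}\label{lemma:energy}
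Let $x=(A,\Phi)$ be a configuration, locally of class $L^2_k$, with
$f=da+\zeta$, where $a\in L^2_k$ and $\zeta$ is closed and compactly supported.
Suppose $E$ has a trivialization outside a compact set in which $A=A_0+a$ and
$\Phi-\Phi_0\in L^2_k$. Then
\begin{equation}\label{eqn:energy}
\int_M\Big(\tfrac12|\nabla\al|^2+|\nabla\beta|^2-\tfrac12|\beta|^2
+\tr(\rho(f^+)\si)\Big)\le\int_M|D_A\Phi|^2+\int_Mi\zeta\wedge\om.
\end{equation}
\end{lemma}

\proof Both sides are continuous under $L^2_k$ changes of $a$ and $\Phi$, so we
may assume that $a$ has compact support and $x=x_0$ outside a compact set.
By \eqref{eqn:lich} we have $D_A^2=P+\rho(f^+)$, where $P$ is formally
self-adjoint and
\[P=\nabla^*\nabla-2\sum_jB_j\nabla_j+Q.\]
Here $Q$ is a bundle endomorphism of size $O(\epsilon)$ which does not depend on
the connection on $E$. For the product connection one has $P\Phi_0=0$ and
$\nabla\Phi_0=0$, hence $Q\Phi_0=0$. Since $B$ interchanges the summands, we get
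\[\int\la P\Phi,\Phi\ra=\int\Big(|\nabla\al|^2+|\nabla\beta|^2
-4\operatorname{Re}\sum_j\la(\nabla_j\al)B_j\Phi_0,\beta\ra
+\la Q\beta,\beta\ra\Big).\]
For small $\epsilon$ the sum of the last two terms is at most
$\frac12(|\nabla\al|^2+|\beta|^2)$ in absolute value. By \eqref{eqn:flux},
\[\int\la\rho(f^+)\Phi,\Phi\ra=\int\tr(\rho(f^+)\si)-\int if\wedge\om,\]
and $\int if\wedge\om=\int i\zeta\wedge\om$ by Stokes' theorem. Adding the two
formulas gives $\int|D_A\Phi|^2$ on the left, and the lemma follows.\done

For $V\subset M$ we define the {\em energy} of $x$ over $V$ by
\[\ce(x;V)=\int_Ve,\qquad e=|\nabla\al|^2+|\nabla\beta|^2+|\si|^2+|f|^2.\]
At any point where $\rho(f^+)=\si$ one has $|\si|^2=4|f^+|^2$, and by
\eqref{eqn:sigma} the integrand on the left of \eqref{eqn:energy} is at least
\begin{equation}\label{eqn:lower}
\tfrac12\big(|\nabla\al|^2+|\nabla\beta|^2+|\si|^2\big).
\end{equation}

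\section{The monopole equations over $M$}
\label{sec:eqns}

Given a metric $g$ and a smooth real $2$--form $\nu$ on $M$, consider the
equations
\begin{equation}\label{eqn:mon}
\rho(F_A^+)=(\Phi\Phi^*)_0+\rho(i\nu^+),\qquad D_A\Phi=0.
\end{equation}
Define $\nu_0$ by $i\nu_0=F_{A_0}-i\om/4$. For $(g,\nu)=(g_0,\nu_0)$ the
equations read
\begin{equation}\label{eqn:standard}
\rho(f^+)=\si,\qquad D_A\Phi=0,
\end{equation}
and $x_0$ is a solution. We only consider pairs $(g,\nu)$ which are
{\em standard outside} some compact set, meaning that they equal
$(g_0,\nu_0)$ there. Spinor bundles for different metrics are identified in the
usual way, and $A_0$ is defined for each $g$ by keeping fixed the connection on
the determinant line. Set
\[\cc=\{(A_0+a,\Phi):a\in L^2_k,\ \Phi-\Phi_0\in L^2_k\},\qquad
\cg=\{u:M\to\mathrm U(1):u-1\in L^2_{k+1}\},\]
and let $\cm(g,\nu)\subset\cc/\cg$ be the moduli space of solutions to
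\eqref{eqn:mon}. Since $|\Phi|\to1$ at infinity, there are no reducibles and
$d^*d+|\Phi|^2:L^2_{k+1}\to L^2_{k-1}$ is invertible. Slices for the action of
$\cg$ are therefore obtained as in \cite[Section~3]{KM2}. Solutions are locally
smooth in a suitable gauge. The aim of this section is the following theorem.

\begin{thm}\label{thm:exist}
If $(g,\nu)$ is standard outside a compact set then $\cm(g,\nu)$ is compact and
non-empty. After a generic perturbation of $\nu$ in a given ball it consists of
an odd number of regular points.
\end{thm}

For $x=(A,\Phi)\in\cc$ let $\cd_x:L^2_k\to L^2_{k-1}$ be the linearization of
\eqref{eqn:mon} at $x$, together with the gauge fixing operator
$(a,\phi)\mapsto d^*a-i\operatorname{Im}\la\phi,\Phi\ra$.

\begin{lemma}\label{lemma:linear}
The moduli space $\cm(g_0,\nu_0)$ consists of the single point $[x_0]$, which
is regular. For all $(g,\nu)$ and $x$, the operator $\cd_x$ is Fredholm of
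index $0$.
\end{lemma}

\proof For a solution of \eqref{eqn:standard} in $\cc$,
Lemma~\ref{lemma:energy} with $\zeta=0$ gives $\nabla\al=0$ and $\si=0$. So
$\beta=0$, $|\al|=1$, and the gauge transformation $\al^{-1}\in\cg$ takes the
solution to $x_0$.

Identify $i\Lambda^1$ with $S^-$ by $a\mapsto b=\rho(a)\Phi_0$, and
$i\Lambda^0\oplus i\Lambda^+$ with $S^+$ by Clifford multiplication on $\Phi_0$.
We have
\[D_{A_0}b=(d^*a+\rho(d^+a))\Phi_0+O(\epsilon)|a|,\qquad
(\Phi_0\phi^*+\phi\Phi_0^*)_0\Phi_0+i\operatorname{Im}\la\phi,\Phi_0\ra\Phi_0
=\phi.\]
Thus, up to a zeroth order term of size $O(\epsilon)$, the operator $\cd_{x_0}$
for the metric $g_0$ is
\[(\phi,b)\mapsto(D_{A_0}b-\phi,\ D_{A_0}\phi+b).\]
This operator is self-adjoint with square $D_{A_0}^2+1$, so its inverse has
$L^2$ norm at most $1$. For small $\epsilon$ it follows that $\cd_{x_0}$ is
invertible, first from $L^2_1$ to $L^2$ and then, by elliptic regularity, from
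$L^2_k$ to $L^2_{k-1}$.

In general $\cd_x$ is elliptic, and outside a compact set it differs from this
invertible operator by a zeroth order term with coefficients in $L^2_k$.
Patching parametrices shows that it is Fredholm. Its index is $0$ because
$(g,x)$ can be deformed to $(g_0,x_0)$.\done

\begin{lemma}\label{lemma:bounds}
Let $(g,\nu)$ be standard outside the compact, codimension~$0$ submanifold $K$,
and let $x=(A,\Phi)\in\cc$ solve \eqref{eqn:mon}.
\begin{description}
\item[(a)] $\sup|\Phi|$ is bounded in terms of $\sup|\nu|$ and a lower bound on
the scalar curvature of $g$.
\item[(b)] Let $\kappa$ be a compactly supported, closed, imaginary $2$--form,
set $F=f+\kappa$, and let $K_1$ be the closed $1$--neighbourhood of $K$ for the
metric $g_0$. There is a constant $C$, depending only on $K$, $\kappa$ and a
bound on $|\Phi|$, such that
\begin{gather}
\|F\|^2_{L^2(K,g)}+\tfrac12\|F\|^2_{L^2(M\setminus K)}
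\le2\|F^+\|^2_{L^2(K,g)}+C,\label{eqn:Fbound}\\
\ce(x;M\setminus K_1)\le C\big(1+\|F\|^2_{L^2(M\setminus K)}\big).
\label{eqn:Ebound}
\end{gather}
\end{description}
\end{lemma}

It is important that $C$ does not otherwise depend on the metric inside $K$.

\medskip
\proof By \eqref{eqn:lich},
\begin{equation}\label{eqn:weitz}
\tfrac12d^*d|\Phi|^2+|\nabla_A\Phi|^2+\tfrac s4|\Phi|^2+\tfrac12|\Phi|^4
+\la\rho(i\nu^+)\Phi,\Phi\ra=0.
\end{equation}
Since $|\Phi|\to1$ at infinity, (a) follows from the maximum principle.

For (b), write $A=A_0+a$ and choose a smooth function $\chi$ which is $0$ on
$K$ and $1$ outside $K_1$. The pair $(A_0+a,\chi\Phi)$ can be regarded as a
configuration for the metric $g_0$, and we apply Lemma~\ref{lemma:energy} to it
with $\zeta=0$. The right hand side of \eqref{eqn:energy} is
$\int|d\chi|^2|\Phi|^2\le C$. On $K_1\setminus K$ the integrand on the left is
bounded below, because $f^+$ is bounded there by \eqref{eqn:standard}. By
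\eqref{eqn:flux} the integral over $K$ equals $\int_Kif\wedge\om$. Choose $\tau$
as in Lemma~\ref{lemma:extend}. Since $f$ is exact,
\[\Big|\int_Kf\wedge\om\Big|=\Big|\int_{M\setminus K}f\wedge\tau\Big|
\le C\|f\|_{L^2(M\setminus K)}.\]
Using \eqref{eqn:lower} outside $K_1$ we obtain
\[\int_{M\setminus K_1}\big(|\nabla\al|^2+|\nabla\beta|^2+|\si|^2\big)
\le C\big(1+\|F\|_{L^2(M\setminus K)}\big).\]
This implies \eqref{eqn:Ebound}. It also gives
\[2\|F^+\|^2_{L^2(M\setminus K)}\le C\big(1+\|F\|_{L^2(M\setminus K)}\big)
\le\tfrac12\|F\|^2_{L^2(M\setminus K)}+C'.\]
Finally $\int F\wedge F=\int\kappa\wedge\kappa$, because $a\in L^2_1$. Hence
$\|F\|^2_{L^2(M,g)}-2\|F^+\|^2_{L^2(M,g)}$ depends only on $\kappa$, and
\eqref{eqn:Fbound} follows.\done

On any open set where $\al$ has no zeros there is a unique gauge in which $\al$
is real and positive. We denote by $y=(\theta,\phi)$ the difference $x-x_0$ in
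that gauge. Thus $\theta=i\operatorname{Im}(\nabla\al/\al)$ and $d\theta=f$.
Let $B_r(p)$ be the ball of radius $r$ about $p$ for the metric $g_0$.

\begin{lemma}\label{lemma:local}
Given $\Lambda<\infty$ there are constants $\delta>0$ and $C_j,C<\infty$ with the
following property. Let $p\in M$ and let $x$ solve \eqref{eqn:standard} over
$B_1(p)$, with $|\Phi|\le\Lambda$ and $\ce(x;B_1(p))\le\Lambda$. Then in a
suitable gauge $\|x-x_0\|_{C^j(B_{3/4}(p))}\le C_j$ for all $j$. If moreover
$\ce(x;B_1(p))\le\delta$, then $|\al|\ge3/4$ on $B_{1/2}(p)$ and
\[\|y\|^2_{L^2_k(B_{1/2}(p))}\le C\,\ce(x;B_1(p)).\]
\end{lemma}

\proof All constants below are independent of $p$ by bounded geometry. Write
$\ce=\ce(x;B_1(p))$, and choose a Coulomb gauge over $B_1(p)$ with
$\|a\|_{L^2_1}\le C\|f\|_{L^2}\le C\ce^{1/2}$. Since $\Phi$ is bounded, the
usual bootstrapping gives the $C^j$ bounds. From $d\al=\nabla\al-a\al$ we get
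$\|d\al\|_{L^2}\le C\ce^{1/2}$. By the Poincar\'e inequality and
\eqref{eqn:sigma}, after a constant gauge transformation
$\|x-x_0\|_{L^2}\le C\ce^{1/2}$. The equations \eqref{eqn:standard} and
$d^*a=0$ can be read as a homogeneous linear elliptic system for $x-x_0$, whose
coefficients are bounded in $C^j(B_{3/4}(p))$. Hence
$\|x-x_0\|_{L^2_{k+1}(B_{1/2}(p))}\le C\ce^{1/2}$. For small $\ce$ this gives
$|\al|\ge3/4$. Passing to the gauge in which $\al>0$ costs one
derivative.\done

\begin{prop}\label{prop:ends}
Let $K\subset M$ be compact and let $x_n\in\cc$ be a sequence of configurations
which solve \eqref{eqn:standard} outside $K$. Suppose
$\sup_{M\setminus K}|\Phi_n|$ and $\ce(x_n;M\setminus K)$ are bounded. Then,
after passing to a subsequence, there is a compact set $K'$ such that
$|\al_n|\ge3/4$ outside $K'$ and $y_n$ converges in $L^2_k(M\setminus K')$.
\end{prop}

Nothing is assumed about $x_n$ or the metric inside $K$. All we use there is
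that $f_n=da_n$ is exact over the whole of $M$.

\medskip
\proof Choose a smooth proper function $h:M\to[0,\infty)$ with $|dh|\le1$, and
set $M_r=\{h\le r\}$. Let $\chi:\R\to[0,1]$ be a smooth function which is $0$
on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$, and set $\chi_r=\chi(h-r)$.

{\bf (i)} By Lemma~\ref{lemma:local} we can pass to a subsequence for which the
energy densities $e_n$ converge locally uniformly outside the
$1$--neighbourhood of $K$. The limit $e$ is integrable by Fatou's lemma. Fix
$r$ such that $M_{r-1}$ contains that neighbourhood and
$\int_{M\setminus M_{r-1}}e<\delta$. By Lemma~\ref{lemma:extend} there is a
compactly supported closed $2$--form $\tau$ with $\tau=\om$ over $M_{r+1}$.

Let $R\ge r+1$ be any number such that $\tau$ is supported in $M_R$. For all
sufficiently large $n$ (depending on $R$) we have
$\ce(x_n;M_{R+2}\setminus M_{r-1})<\delta$. By Lemma~\ref{lemma:local},
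$y_n=(\theta_n,\phi_n)$ is then defined over $M_{R+1}\setminus M_r$. Covering
the shell $S=M_{R+1}\setminus M_R$ by balls with bounded multiplicity we get
\begin{equation}\label{eqn:shell}
\|y_n\|^2_{L^2_1(S)}\le C\,\ce(x_n;M_{R+2}\setminus M_{R-1}).
\end{equation}
Here and below $C$ is independent of $R$ and $n$.

{\bf (ii)} For such $n$ we discard the inner part of $x_n$. Let $x'_n$ be the
configuration which equals $x_0$ over $M_R$, equals $x_0+\chi_Ry_n$ over $S$,
and equals $x_n$ outside $M_{R+1}$. The last two pieces are glued by means of
the phase of $\al_n$, so the underlying line bundle $E$ may be non-trivial.
For $t=r,R$ define a closed, compactly supported $2$--form
\[\zeta_t=\begin{cases}
f_n&\text{on }M_t,\\
f_n-d(\chi_t\theta_n)&\text{on }M_{t+1}\setminus M_t,\\
0&\text{elsewhere}.
\end{cases}\]
The curvature of $x'_n$ is $f'_n=da_n-\zeta_R$. The difference
$\zeta_R-\zeta_r=d((\chi_r-\chi_R)\theta_n)$ has a compactly supported
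primitive. Moreover, $\tau=\om$ on the support of $\zeta_r$, whereas
$\zeta_R=f_n$ on the supports of both $\tau$ and $\zeta_r$. As $f_n$ is exact,
it follows that
\begin{gather}
\int\zeta_R\wedge\om=\int\zeta_r\wedge\om=\int\zeta_r\wedge\tau
=\int\zeta_R\wedge\tau=\int f_n\wedge\tau=0,\label{eqn:area}\\
\int f'_n\wedge f'_n=\int\zeta_R\wedge\zeta_R=\int\zeta_r\wedge\zeta_R
=\int\zeta_r\wedge f_n=0.\label{eqn:square}
\end{gather}

{\bf (iii)} Apply Lemma~\ref{lemma:energy} to $x'_n$. The last term in
\eqref{eqn:energy} vanishes by \eqref{eqn:area}. The remaining integrands vanish
over $M_R$. Over $S$ they are bounded in absolute value by
$C(|y_n|^2+|\nabla y_n|^2)$, as is $|f'_n|^2$. Outside $M_{R+1}$ the equations
\eqref{eqn:standard} hold. By \eqref{eqn:lower}, therefore,
\[\int_{M\setminus M_{R+1}}\big(|\nabla\al_n|^2+|\nabla\beta_n|^2+|\si_n|^2\big)
\le C\|y_n\|^2_{L^2_1(S)}.\]
The same bound then holds for $\|(f'_n)^+\|^2_{L^2(M)}$, which equals
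$\frac12\|f'_n\|^2_{L^2(M)}$ by \eqref{eqn:square}. Combining this with
\eqref{eqn:shell} and letting $n\to\infty$ we obtain
\[\limsup_{n\to\infty}\ce(x_n;M\setminus M_{R+1})
\le C\int_{M\setminus M_{R-1}}e.\]
The right hand side tends to $0$ as $R\to\infty$. By Lemma~\ref{lemma:local}
there is thus a compact set $K'$ outside which $|\al_n|\ge3/4$ for all large
$n$, and the $L^2_k$ norm of $y_n$ over $M\setminus M_R$ tends to $0$ as
$R\to\infty$, uniformly in these $n$. The $y_n$ are also locally bounded in
every $C^j$ norm, so a subsequence converges in
$L^2_k(M\setminus K')$.\done

\begin{prop}\label{prop:compact}
Let $(g_n,\nu_n)$ be standard outside a fixed compact set $K$ and converge in
$C^\infty$ to $(g,\nu)$. Then any sequence $[x_n]\in\cm(g_n,\nu_n)$ has a
subsequence which converges in $\cc/\cg$ to a point of $\cm(g,\nu)$.
\end{prop}

\proof By Lemma~\ref{lemma:bounds}(a) the $\Phi_n$ are uniformly bounded, hence
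so are the $f_n^+$. Part (b) with $\kappa=0$ bounds $\|f_n\|_{L^2(M)}$ and
$\ce(x_n;M\setminus K_1)$. Thus Proposition~\ref{prop:ends} applies. Let $w_n$
be the gauge transformation over $M\setminus K'$ which makes $\al_n$ positive.

Let $N$ be a compact, codimension~$0$ submanifold containing $K'$ in its
interior. By the usual compactness theorem for monopoles with bounded spinor
and $L^2$--bounded curvature, we can pass to a subsequence and find gauge
transformations $u_n$ near $N$ such that $u_n(x_n)$ converges in $C^\infty$
over $N$. Then $u_nw_n^{-1}$ converges over a collar of $\partial N$. For a fixed
large $m$ and all $n\ge m$, the maps $u_nu_m^{-1}$ and $w_nw_m^{-1}$ are
therefore close on the collar. Interpolating between them by cutting off the
logarithm of their ratio, we obtain $v_n\in\cg$ such that $v_n(x_n)$ converges
in $\cc$.\done

\noindent{\em Proof of Theorem~\ref{thm:exist}:} Compactness is a special case
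of Proposition~\ref{prop:compact}. Since all solutions are irreducible,
perturbations of $\nu$ supported in a ball suffice for transversality, by the
usual argument using unique continuation and the Sard--Smale theorem (see
\cite{Fr2,KM2}). This holds for moduli spaces as well as for one-parameter
families of them. Let $\nu'$ be a generic perturbation of $\nu$, and join
$(g_0,\nu_0)$ to $(g,\nu')$ by a generic path which is standard outside a fixed
compact set. By Lemma~\ref{lemma:linear} and Proposition~\ref{prop:compact} the
parametrized moduli space is a compact $1$--manifold with boundary
$\{[x_0]\}\sqcup\cm(g,\nu')$. Hence $\cm(g,\nu')$ has an odd number of points.
Letting $\nu'\to\nu$ and using Proposition~\ref{prop:compact} once more, we see
that $\cm(g,\nu)$ is non-empty.\done

\section{Applying the existence theorem}
\label{sec:apply}

Both parts of Theorem~\ref{thm:open} are proved by stretching a neck, as in the
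closed case. Given a closed hypersurface $Y\subset M$ with a Riemannian metric,
we consider pairs $(g_T,\nu)$ for which a fixed collar of $Y$ is isometric to
$[-T,T]\times Y$. We require that $\nu=0$ on the collar, and that the pair be
independent of $T$ off the collar and standard outside a fixed compact,
codimension~$0$ submanifold $K$. By Theorem~\ref{thm:exist} there is a solution
$x_T=(A_T,\Phi_T)$ for every $T$. By Lemma~\ref{lemma:bounds}(a), $|\Phi_T|$ is
bounded independently of $T$.

\medskip
\noindent{\em Proof of Theorem~\ref{thm:open}\,(i):} Write $M=M_1\cup_YM_2$ and
give $Y$ a metric of positive scalar curvature. Suppose, for a contradiction,
that each $M_j$ is either non-compact, or compact with $b_2^+(M_j)>0$.

Let $\tilde M_j$ be $M_j$ with a half-infinite tube $\R_+\times Y$ attached. Let
$\cm_j$ be the moduli space of monopoles over $\tilde M_j$ which are asymptotic
along the tube to the unique, reducible monopole over $Y$, and which differ from
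$x_0$ by an element of $L^2_k$ on the remaining ends, if there are any. On the
tube we use exponentially weighted spaces as in \cite{Fr2}. The deformation
operators are Fredholm, by the theory of tubular ends together with the
invertibility established in Lemma~\ref{lemma:linear}. The addition formula for
the index is local to the neck, so the expected dimensions $d_j$ of $\cm_j$
satisfy
\[d_1+1+d_2=\operatorname{ind}\cd_x=0.\]
Here the $1$ is the dimension of the stabilizer of the monopole over $Y$.

We choose $\nu$ generically in a ball in each $M_j$. Then $\cm_j$ contains no
reducibles. If $M_j$ is non-compact this is because $|\Phi|\to1$ on some end,
and otherwise it is because $b_2^+(M_j)>0$. Hence both moduli spaces are
regular. Since one of $d_1,d_2$ is negative, one of $\cm_1,\cm_2$ is empty.

Now consider the solutions $x_T$. On the neck, \eqref{eqn:weitz} gives
$d^*d|\Phi_T|^2+\frac s2|\Phi_T|^2\le0$. By the maximum principle,
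\begin{equation}\label{eqn:decay}
|\Phi_T|^2\le Ce^{-\lambda(T-|t|)}\quad\text{on }[-T,T]\times Y,
\end{equation}
with $C$ and $\lambda>0$ independent of $T$. Since $H_2(Y;\R)=0$,
Lemma~\ref{lemma:extend} provides a compactly supported closed form $\kappa$
which equals $F_{A_0}$ on the collar. Then $F=f+\kappa$ equals $F_{A_T}$ on the
neck, and \eqref{eqn:mon} and \eqref{eqn:decay} show that
$\|F^+\|_{L^2(K,g_T)}$ is bounded. By Lemma~\ref{lemma:bounds}(b), so are
$\|F\|_{L^2(M,g_T)}$ and $\ce(x_T;M\setminus K_1)$.

Thus, for some sequence $T\to\infty$, the $x_T$ converge modulo gauge over
compact subsets of $\tilde M_1$ and $\tilde M_2$. By Proposition~\ref{prop:ends}
and the patching argument of Proposition~\ref{prop:compact}, we can take the
convergence to be in $L^2_k$ on the ends of $M$. On each tube the limit has
square integrable curvature and, by \eqref{eqn:decay}, an exponentially decaying
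spinor. As $Y$ is a rational homology sphere of positive scalar curvature, the
limit converges exponentially along the tube, in a suitable gauge, to the
reducible monopole \cite{Fr2}. We have therefore found a point in each of
$\cm_1$ and $\cm_2$, which is a contradiction.\done

\noindent{\em Proof of Theorem~\ref{thm:open}\,(ii):} We follow the argument of
Kronheimer--Mrowka \cite{KM1}, with \eqref{eqn:Fbound} replacing the Chern--Weil
formula. Let $n=\Sigma\cdot\Sigma$, and blow up $M$ symplectically at $n$
points. The result is admissible, since the null classes and their areas are
unchanged. Tubing $\Sigma$ to the exceptional spheres, suitably oriented, gives
a surface of the same genus and square $0$. Its class is not null, and the
absolute value of its pairing with $c_1$ has increased by $n$. We may therefore
assume $\Sigma\cdot\Sigma=0$.

Let $K=D^2\times\Sigma$ be a tubular neighbourhood, and let $Y=S^1\times\Sigma$
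be the boundary of a smaller one. Give $Y$ the product metric in which $S^1$
has length $1$ and $\Sigma$ has area $1$ and constant curvature. Then
$s=-4\pi(2\gamma-2)$ on the neck. Because $[\Sigma]$ is not null,
Lemma~\ref{lemma:extend} provides a compactly supported closed form $\kappa$
which equals $F_{A_0}$ over $K$. Thus $F=F_{A_T}$ over $K$.

Integrate \eqref{eqn:weitz} against a cut-off function on the neck which equals
$1$ on $[1-T,T-1]\times Y$, and use
$\frac14|s||\Phi|^2\le\frac14|\Phi|^4+\frac1{16}s^2$. Since
$|F^+|^2=\frac18|\Phi_T|^4$ on the neck, this gives
\[2\|F^+\|^2_{L^2(K,g_T)}\le2T\cdot\frac{s^2}{16}+C
=2T\pi^2(2\gamma-2)^2+C.\]
On the other hand, $iF/\pi$ integrates to $\la c_1(M,\om),[\Sigma]\ra$ over each
parallel copy of $\Sigma$ in the neck, so
\[\|F\|^2_{L^2(K,g_T)}\ge2T\pi^2\la c_1(M,\om),[\Sigma]\ra^2.\]
Insert these two estimates in \eqref{eqn:Fbound} and let $T\to\infty$.\done

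\noindent{\em Proof of Theorem~\ref{thm:closed}:} Let $\Gamma$ be the quotient
of $\pi_1(Z_0)$ by the normal closure of the image of $\pi_1(Y)$, and suppose
$\Gamma\ne1$. By van Kampen's theorem, $\Gamma$ is also the quotient of
$\pi_1(X)$ by the normal closure of the image of $\pi_1(Z_1)$. Let $p:M\to X$ be
the corresponding regular cover, equipped with the pull-back of the symplectic
form $\om$. It consists of a connected cover of $Z_0$, with one copy of $Z_1$
attached for each element of $\Gamma$. Since $Y$ is a rational homology sphere,
there is an orthogonal decomposition
\[H_2(X;\R)=H_2(Z_0;\R)\oplus H_2(Z_1;\R)\]
in which the first summand is negative definite. In particular,
$b_2^+(Z_1)=b_2^+(X)>0$. Cut $M$ along the boundary of one copy of $Z_1$.

If $\Gamma$ is finite then $M$ is closed and both pieces have $b_2^+>0$. All
Seiberg--Witten invariants of $M$ then vanish \cite{KM3}, which contradicts
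Taubes' theorem. This is the argument of \cite{KMT}.

Suppose $\Gamma$ is infinite. Then $M$ is non-compact and has bounded geometry,
and we claim that it is admissible. For $c,b\in H_2(M;\R)$ one has
\[p_*c\cdot p_*b=\sum_{u\in\Gamma}c\cdot u_*b,\]
where only finitely many terms are non-zero. If $c$ is null, then $p_*c$ is
therefore orthogonal to the image of $p_*$. This image contains both
$H_2(Z_1;\R)$ and $p_*c$ itself. So $p_*c$ lies in the negative definite
summand and has square $0$, which forces $p_*c=0$. Hence
$\la[p^*\om],c\ra=\la[\om],p_*c\ra=0$, and the claim is proved.

Of the two pieces of $M$, one is $Z_1$, which has $b_2^+>0$, and the other is
non-compact. This contradicts Theorem~\ref{thm:open}\,(i). Therefore
$\Gamma=1$.\done

\begin{thebibliography}{99}

\bibitem{Fr1} K.~A.~Fr\o yshov, {\em A generalized blow-up formula for
Seiberg--Witten invariants}, arXiv preprint, April 2006.

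\bibitem{Fr2} K.~A.~Fr\o yshov, {\em Compactness and gluing theory for
monopoles}, Geom.\ Topol.\ Monogr.\ 15, 2008.

\bibitem{G1} R.~E.~Gompf, {\em A new construction of symplectic manifolds},
Ann.\ of Math.\ 142 (1995), 527--595.

\bibitem{G2} R.~E.~Gompf, {\em Handlebody construction of Stein surfaces},
Ann.\ of Math.\ 148 (1998), 619--693.

\bibitem{Gr} M.~Gromov, {\em Partial differential relations}, Springer, 1986.

\bibitem{HK} M.~J.~D.~Hamilton and D.~Kotschick, {\em Minimality and
irreducibility of symplectic four-manifolds}, Int.\ Math.\ Res.\ Not.\ (2006).

\bibitem{K} D.~Kotschick, {\em The Seiberg--Witten invariants of symplectic
four-manifolds (after C.~H.~Taubes)}, S\'eminaire Bourbaki, Ast\'erisque 241
(1997), 195--220.

\bibitem{KMT} D.~Kotschick, J.~W.~Morgan and C.~H.~Taubes, {\em Four-manifolds
without symplectic structures but with nontrivial Seiberg--Witten invariants},
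Math.\ Res.\ Lett.\ 2 (1995), 119--124.

\bibitem{KM1} P.~B.~Kronheimer and T.~S.~Mrowka, {\em The genus of embedded
surfaces in the projective plane}, Math.\ Res.\ Lett.\ 1 (1994), 797--808.

\bibitem{KM2} P.~B.~Kronheimer and T.~S.~Mrowka, {\em Monopoles and contact
structures}, Invent.\ Math.\ 130 (1997), 209--255.

\bibitem{KM3} P.~B.~Kronheimer and T.~S.~Mrowka, {\em Monopoles and
three-manifolds}, Cambridge University Press, 2007.

\bibitem{L} P.~Lisca, {\em Symplectic fillings and positive scalar curvature},
Geom.\ Topol.\ 2 (1998), 103--116.

\bibitem{T} C.~H.~Taubes, {\em The Seiberg--Witten invariants and symplectic
forms}, Math.\ Res.\ Lett.\ 1 (1994), 809--822.

\bibitem{Z} B.~Zhang, {\em Monopoles and foliations without holonomy-invariant
transverse measure}, J.\ Symplectic Geom.\ 20 (2022).

\end{thebibliography}

\end{document}
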